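# The optimal boundary Harnack inequality across nodal sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ and $v$ solve second order elliptic equations with analytic coefficients in a ball of $\mathbb R^n$, and let $N$ be the doubling index of $u$. If $u$ and $v$ have the same zero set, we prove that $\sup|v/u|\le e^{CN}\inf|v/u|$ in a smaller ball. If $v$ merely vanishes where $u$ does, we bound every $C^k$ norm of $v/u$ with constant $e^{C_kN}$. Both estimates hold in all dimensions and across the singular set, and both are optimal in $N$. They rest on a quantitative form of the Brelot–Choquet theorem on nonnegative factors of harmonic polynomials. For Lipschitz coefficients we bound $v/u$ with constant $N^{CN}$, and we show that this larger constant is optimal on a single nodal domain.

## 1. Introduction

Let $n\ge2$. For a bounded nontrivial solution $u$ of an elliptic equation in $B_2\subset\mathbb R^n$, write
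$$Z(u)=\{u=0\},\qquad N=N(u)=2+\log\frac{\sup_{B_2}|u|}{\sup_{B_1}|u|}.$$
The boundary Harnack principle on nodal domains concerns the ratio $w=v/u$, where $v$ is a second solution with $Z(u)\subseteq Z(v)$.

### Previous results

Near regular points of $Z(u)$, this is the higher order boundary Harnack principle of De Silva and Savin [DS1]. Terracini, Tortone and Vita [TTV1] derived it from the degenerate equation $\operatorname{div}(u^2A\nabla w)=0$. Dong, Jeon and Vita [DJV] extended it to coefficients of Dini mean oscillation. In [DJV] singular zeros are excluded, and the constants depend on $u$ and $Z(u)$.

Across singular zeros the following is known.

* For planar harmonic functions with the same zero set $Z$, Mangoubi [Ma] proved $|\nabla\log|w||\le C_Z$. For $Z=\{\operatorname{Im}z^k=0\}$ he obtained $C_Z\le Ck$.
* Logunov and Malinnikova [LM1, LM2] proved analyticity of $w$, the Harnack inequality and derivative bounds for harmonic functions in all dimensions, with constants depending on $Z$.
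* For Lipschitz coefficients, Lin and Lin [LL] proved Harnack and Hölder estimates that are uniform for bounded doubling index. Uniform $C^{1,\alpha}$ estimates in the plane are in [TTV2].
* Vita [V] recently proved $C^{k,\alpha}$ estimates of every order in all dimensions, again uniform for bounded doubling index. His proof is by compactness.

These results settle the regularity of $w$, but they do not determine how the constants grow with the complexity of the nodal set. To my knowledge the optimal growth was known only for model sets such as Mangoubi's. We determine it for all equations with analytic coefficients. The results are new for harmonic functions.

### New results

Let $U^\delta$ denote the $\delta$-neighbourhood of $U$ in $\mathbb C^n$. Fix $\lambda>0$. Call
$$\mathcal L=\sum a_{ij}\partial_i\partial_j+\sum b_i\partial_i+c$$
*admissible* if its coefficients are holomorphic and bounded by $1/\lambda$ in $B_2^\lambda$, they are real in $B_2$, and $(a_{ij})$ is symmetric with $(a_{ij})\ge\lambda I$ in $B_2$.

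In A–C below, $\mathcal L$ and $\mathcal L'$ are admissible, $u\not\equiv0$ and $v$ are real, $\mathcal Lu=\mathcal L'v=0$ in $B_2$, and $N=N(u)<\infty$. Constants depend only on $n$ and $\lambda$. Put
$$\Theta=N^{2/3}(\log N)^{1/3}.$$

**Theorem A (Harnack inequality).** If $Z(u)=Z(v)$, then
$$\sup_{B_1}\Big|\frac vu\Big|\le e^{CN}\inf_{B_1}\Big|\frac vu\Big|,\qquad \sup_{B_1}\Big|\nabla\log\Big|\frac vu\Big|\Big|\le e^{C\Theta}.$$

Nothing is assumed about the growth of $v$, and the two operators may differ. The main step needs no equation for the numerator.

**Theorem B (division).** Let $f$ be holomorphic and bounded in $B_2^\lambda$, and suppose that $f$ vanishes on the real set $Z(u)$. Then $f/u$ extends holomorphically to $B_1^\delta$ with $\delta=e^{-C\Theta}$, and
$$\sup_{B_1^\delta}\Big|\frac fu\Big|\le e^{CN}\,\frac{\sup_{B_2^\lambda}|f|}{\sup_{B_2}|u|}.$$

**Corollary C (higher order boundary Harnack principle).** If $Z(u)\subseteq Z(v)$, then for every multi-index $\alpha$,
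$$\sup_{B_1}\Big|\partial^\alpha\frac vu\Big|\le \alpha!\,e^{CN+C|\alpha|\Theta}\,\frac{\sup_{B_2}|v|}{\sup_{B_2}|u|}.$$

The factor $e^{CN}$ is optimal in all three statements. To see this, take $u=e^{Mx_1}\sin Mx_2$ and $v=e^{-Mx_1}\sin Mx_2$ (with $\lambda$ small in Theorem B). Then $N\asymp M$ and $v/u=e^{-2Mx_1}$.

**Corollary D.** Let $u\not\equiv0$ and $v$ be harmonic functions with the same zero set $Z$.

1. If they are defined in $B_8$, then
$$\sup_{B_1}|v/u|\le \exp\big(C_n(1+\mathcal H^{n-1}(Z\cap B_4))\big)\inf_{B_1}|v/u|.$$
2. If they are entire and $\log\sup_{B_R}|u|\le C(\log R)^\gamma$ for large $R$, with $\gamma<5/2$, then $v$ is a multiple of $u$.

The same example shows that part 1 is optimal. Part 1 uses a theorem from the recent preprint of Wang [W], which is not needed elsewhere.

**Theorem E (Lipschitz coefficients).** Let $\operatorname{div}(A\nabla u)=0$ in $B_2$, where $A$ is symmetric, uniformly elliptic and Lipschitz, and let $N=N(u)<\infty$. Let $D$ be a union of nodal domains of $u$. Suppose that $v\in C(B_2)$ solves the same equation in $D$ and vanishes outside $D$. Then
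$$|v|\le N^{CN}\,\frac{\sup_{B_2}|v|}{\sup_{B_2}|u|}\,|u|\quad\text{in }B_1,$$
where $C$ depends only on $n$ and the bounds for $A$. For $n\ge3$ the order $N^{CN}$ is optimal, even when $A=I$.

The choice $D=\{u\ne0\}$ covers solutions with $Z(u)\subseteq Z(v)$. The optimality statement shows that Corollary C cannot be proved one nodal domain at a time.

Two questions remain open here. I do not know whether $e^{C\Theta}$ in Theorem A can be replaced by $CN$. Nor do I know whether the constant $e^{CN}$ is valid for two solutions in the whole ball when the coefficients are only Lipschitz.

### Idea of the proof

Write $f/u=p/q$ in lowest terms. Then $u=gq$, and $q\ge0$ at real points, so we need a lower bound for a nonnegative factor of a solution.

Brelot and Choquet [BC] observed that a homogeneous harmonic polynomial has no nonconstant factor of this kind. Indeed, $u$ is orthogonal on the sphere to $g$, which has lower degree, whereas $ug=g^2q\ge0$. This observation underlies the division results used in [Mu, LM1, V]; see also [R].

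We make it quantitative. If $q$ has effective degree $d$ over a range of scales, we show that the frequency of $u$ drops by at least $cd$ per scale. The total drop is at most $N$, so the degrees of $q$, summed over all scales, are at most $CN$. This sum is essentially $-\log q(0)$.

Dividing by $q$ on balls would lose a factor $\log(N/d)$ in this argument. We avoid the loss by dividing in thin neighbourhoods of real two-planes.

## 2. Tools

Real and complex Euclidean balls are denoted $B_r$ and $\mathbb B_r$. The sphere $S=\partial B_1$ carries its probability measure. The product $z\cdot w=\sum z_jw_j$ is bilinear. A holomorphic function is *real* if it is real at real points. For convex functions, a prime denotes the right derivative.

### 2.1. Standard facts

**(F1)** A solution $v$ of an admissible equation in $B_r(x)\subset B_2$ extends holomorphically to $\mathbb B_{cr}(x)$, where $|v|\le C\sup_{B_r(x)}|v|$. See [MN].

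**(F2)** There is $\vartheta=\vartheta(n)\in(0,1)$ such that, for holomorphic $f$ and real $x$,
$$\sup_{\mathbb B_{2r}(x)}|f|\le C\big(r^{-n}\|f\|_{L^1(B_r(x))}\big)^{\vartheta}\Big(\sup_{\mathbb B_{4r}(x)}|f|\Big)^{1-\vartheta}.$$
To see this, truncate the Taylor series at degree $k$, use $\sup_{\mathbb B_2}|p|\le C^{k+1}\|p\|_{L^1(B_1)}$ for polynomials of degree $k$, and optimize in $k$.

**(F3)** If $\sup_{B_2}|u|=1$, then $\sup_{B_r(x)}|u|\ge e^{-C(r)N}$ for $x\in B_{7/4}$ and $r\le1/8$. This follows from (F1) and (F2) along a chain of balls.

If $f=\sum f_k$ is the expansion of $f$ into homogeneous polynomials, set
$$\|f\|_r=\sum_k r^k\max_S|f_k|.$$
A homogeneous polynomial on Euclidean space has the same norm as its symmetric multilinear form [Ba]. Together with Cauchy's inequality, this gives
$$\|fg\|_r\le\|f\|_r\|g\|_r,\qquad \|\partial^\alpha f\|_r\le|\alpha|!\,h^{-|\alpha|}\|f\|_{r+h},\qquad \|f\|_r\le2\sup_{\mathbb B_{2r}}|f|,\tag{2.1}$$
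$$|f(e^{i\theta}(x+iy))|\le\|f\|_{|x|+|y|}\qquad(x,y\in\mathbb R^n,\ \theta\in\mathbb R).\tag{2.2}$$
We also use the standard bound, for polynomials of degree at most $k$,
$$\max_S|p|\le C(k+1)^n\|p\|_{L^2(S)}.\tag{2.3}$$

### 2.2. Division and extrapolation

**Lemma 2.1.** Let $K\subset\mathbb C^n$ be compact, convex and balanced. Let $q$ be holomorphic near $9K$, with $0<\sup_{9K}|q|\le e^D\sup_K|q|$. If $z\in K$, $0<\eta\le1$, and $g$ is holomorphic near $z+\eta K$, then
$$|g(z)|\,\sup_K|q|\le(4/\eta)^{6D}\sup_{z+\eta K}|gq|.$$

*Proof.* Normalize so that $\sup_K|q|=|q(z_1)|=1$, with $z_1\in K$. Put $\phi(\zeta)=q(z+\zeta(z_1-z))$. Then $|\phi|\le e^D$ for $|\zeta|\le4$, and $|\phi(1)|=1$.

Let $\mu(r)$ be the mean of $\log|\phi|$ over $|\zeta|=r$. The function $D-\log|\phi|$ is nonnegative and superharmonic. The Poisson kernel of the disc $|\zeta|<2$ at the point $1$ is at least $1/3$. Hence $D\ge(D-\mu(2))/3$, that is, $\mu(2)\ge-2D$.

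Since $\mu(4)\le D$ and $\mu$ is convex in $\log r$,
$$\mu(\eta/2)\ge-2D-3D\log_2(4/\eta)\ge-6D\log(4/\eta).$$
The disc $|\zeta|\le\eta/2$ is mapped into $z+\eta K$. Apply the sub-mean value inequality to $\log|g|=\log|gq|-\log|q|$ on this disc. ∎

**Lemma 2.2.** Let $p$ be a polynomial in one variable, of degree less than $J$, with values in a complex normed space. Suppose that $\|p(e^{2s})\|\le Me^{\mu s}$ for $|s-s_0|\le2$, where $\mu\in\mathbb R$. Then for all $\sigma\in\mathbb C$,
$$\|p(\sigma)\|\le M\,C^J\max(1,|\sigma|e^{-2s_0})^J\,e^{\mu s_0-|\mu|}.$$

*Proof.* On one of the intervals $[s_0-2,s_0-1]$ and $[s_0+1,s_0+2]$ we have $\mu s\le\mu s_0-|\mu|$. Apply the Chebyshev–Bernstein bound for the growth of a polynomial outside the corresponding $\sigma$-interval. ∎

### 2.3. Spherical harmonics near a two-plane

Let $\mathcal N$ be the set of vectors $\xi=a+ib$ with $a,b\in\mathbb R^n$ orthonormal. It carries a unique $O(n)$-invariant probability measure, which is also invariant under $\xi\mapsto e^{i\theta}\xi$.

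Given $\xi\in\mathcal N$, write each $z\in\mathbb C^n$ as
$$z=\tfrac12(z_+\xi+z_-\bar\xi)+z',\qquad z_+=z\cdot\bar\xi,\quad z_-=z\cdot\xi,\quad z'\perp a,b.$$
Then $z\cdot z=z_+z_-+z'\cdot z'$ and $|z|^2=\frac12(|z_+|^2+|z_-|^2)+|z'|^2$. For $0<\rho\le1/8$ put
$$K_\xi=\{|z_+|\le1,\ |z_-|\le1,\ |z'|\le\rho\},\qquad \Omega_\xi=\{|z_-|\le\tfrac12|z_+|,\ |z'|\le\rho|z_+|\}.$$
Note that
$$K_{\bar\xi}=K_\xi,\qquad \mathbb B_\rho\subset K_\xi\subset\mathbb B_2,\qquad y\in(1+|y'|/\rho)K_\xi\ \text{ for }y\in S.\tag{2.4}$$

Let $\mathcal H_k$ be the space of homogeneous harmonic polynomials of degree $k$, and let $D_k=\dim\mathcal H_k\le(k+1)^n$. For $y\in S$, let $Z_k(z,y)$ be the average of $(z\cdot\nu)^k$ over those $\nu\in\mathcal N$ with $\operatorname{Re}\nu=y$. As a function of $z$, this is the zonal harmonic with pole $y$, normalized by $Z_k(y,y)=1$. Hence $D_kZ_k$ is the kernel of the orthogonal projection of $L^2(S)$ onto $\mathcal H_k$ [SW, Ch. IV].

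**Lemma 2.3.** For $z\in\Omega_\xi$ and $y\in S$,
$$|Z_k(z,y)|\le|z_+|^k\exp\big(k(4\rho^2-|y'|^2/16)\big).$$
Moreover, $|f(z)|\le\|f\|_{|z_+|\exp(4\rho^2)}$ for every power series $f$.

*Proof.* Let $\nu\in\mathcal N$, and put $\alpha=|\nu_-|/2$, $\beta=|\nu_+|/2$, $s=|\nu'|$. From $|\nu|^2=2$ and $\nu\cdot\nu=0$ we get
$$\alpha^2+\beta^2=1-s^2/2,\qquad 2\alpha\beta\le s^2/2.$$
Thus $\alpha+\beta\le1$ and $\alpha\le1-s^2/4$, so $\alpha+\beta/2\le1-s^2/8$. Since $z\cdot\nu=\frac12(z_+\nu_-+z_-\nu_+)+z'\cdot\nu'$, it follows that
$$|z\cdot\nu|\le|z_+|(1-s^2/8+\rho s)\le|z_+|\exp(4\rho^2-s^2/16).$$
If $\operatorname{Re}\nu=y$, then $s\ge|y'|$. This proves the first claim.

For the second, choose $\theta$ so that $e^{-2i\theta}z\cdot z$ is real. Then $z=e^{i\theta}(r_1a_1+ir_2b_1)$, with $a_1,b_1$ orthonormal and $r_1,r_2\ge0$. Taking $\nu=a_1-ib_1$ gives $r_1+r_2\le|z_+|e^{4\rho^2}$, and (2.2) applies. ∎

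For $L>0$, put $z_\xi=\frac12(e^L\xi+e^{-L}\bar\xi)$.

**Lemma 2.4.** There are numbers $\gamma_k\ge c(n)(k+1)^{-n}e^{2kL}$ such that, for $H\in\mathcal H_k$ and $g$ holomorphic in $\mathbb B_{e^L}$,
$$\int_{\mathcal N}H(z_{\bar\xi})\,g(z_\xi)\,d\xi=\gamma_k\int_SHg.$$

*Proof.* All the points involved lie on the quadric $z\cdot z=1$, where every polynomial is a sum of harmonic ones. By Taylor approximation we may therefore assume that $g\in\mathcal H_j$.

Put $z(\xi,\zeta)=\frac12(\zeta\xi+\zeta^{-1}\bar\xi)$. The Laurent polynomial
$$\zeta\mapsto\int_{\mathcal N}H(z(\xi,\zeta))\,g(z(\xi,e^{2L}\zeta))\,d\xi$$
is constant on $|\zeta|=1$, and hence is constant. At $\zeta=e^{-L}$ it equals the left side of the lemma. At $\zeta=1$ it equals
$$\int_{\mathcal N} H(a)\,g(a\cosh2L+ib\sinh2L)\,d\xi.$$

Averaging $g$ over the orthogonal maps that fix $a$ gives $g(a)Z_j(\cdot,a)$. So the last integral is $\gamma_j\int_SHg$, where $\gamma_j$ is the average of
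$$(\cosh2L-(b\cdot\eta)\sinh2L)^j$$
over unit vectors $\eta\perp a$. The integral $\int_SHg$ vanishes unless $j=k$, which proves the identity.

The averaged quantity is positive, and it is at least $ce^{2jL}$ when $|\eta+b|\le1/(j+1)$. This gives the lower bound. ∎

## 3. Nonnegative factors of solutions

**Theorem 3.1.** Let $N\ge2$. Let $u,g,q,c_\alpha$ be real holomorphic functions in $\mathbb B_{100}$ such that
$$\Delta u=\sum_{|\alpha|\le2}c_\alpha\partial^\alpha u,\qquad |c_\alpha|\le\Lambda,\qquad c_\alpha(0)=0\ \text{ for }|\alpha|=2.\tag{3.1}$$
Suppose that $u=gq$, that $q\ge0$ at real points, and that
$$|u|,|q|\le1\ \text{ in }\mathbb B_{100},\qquad \sup_{\mathbb B_1}|u|\ge e^{-N},\qquad\sup_{\mathbb B_1}|q|\ge e^{-N}.$$
Then $|q|\ge e^{-CN}$ in $\mathbb B_\delta$, where $\delta=e^{-C\Theta}$ and $C=C(n,\Lambda)$.

We may increase $N$, so we assume that it is large. Define
$$\ell(t)=\log\|u\|_{e^t},\qquad Q(t)=\log\sup_{\mathbb B_{e^t}}|q|.$$
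Both functions are convex and nondecreasing. The derivative $\ell'$ plays the role of the frequency of $u$, and $Q'$ that of the degree of $q$.

We have $\ell(1)\ge-N$, $\ell(3)\le\log2$, $Q(0)\ge-N$ and $Q(4)\le0$. Therefore
$$0\le\ell'\le N\quad\text{and}\quad0\le Q'\le N\qquad\text{on }(-\infty,1].\tag{3.2}$$

### 3.1. Polyharmonic approximation

Polyharmonic replacements of bounded order appear in [V]. We need orders that grow with $N$. For harmonic $u$, one can take $J=1$ and $E=0$ throughout Section 3.

**Lemma 3.2.** For each integer $1\le J\le N$ we can write $u=P+E$, where $\Delta^JP=0$ and
$$\|E\|_r\le N^C\big(C\sqrt r\,N^2/J^2\big)^J\|u\|_r\qquad(0<r\le1/2).$$

*Proof.* Put $h=r/N$. For $0\le j\le J$, put $r_j=r+(J+1-j)h$ and $a_j=\|\Delta^ju\|_{r_j}$. By (3.2), $a_0\le e^{J+1}\|u\|_r$.

Let $\mathcal D=\Delta_y+2\nabla_y\cdot\nabla_x$. Equation (3.1) gives
$$\Delta^{j+1}u(x)=\sum_{p=0}^j\binom jp\sum_{\alpha}\mathcal D^p\big[c_\alpha(y)\,\partial^\alpha\Delta^{j-p}u(x)\big]_{y=x}.$$
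We estimate the terms in the norm $\|\cdot\|_{r_{j+1}}$. The term $p=0$ is at most $Crh^{-2}a_j$, because $c_\alpha(0)=0$ for $|\alpha|=2$ and $h\le r$.

For $p\ge1$, the operator $\mathcal D^p$ is a sum of $(3n)^p$ monomials $\partial_y^\beta\partial_x^\gamma$ with $|\gamma|\le p$ and $|\beta|=2p-|\gamma|$. We have $r_{j-p}-r_{j+1}=(p+1)h$ and $p\le1/h$. By (2.1), each monomial contributes at most
$$C(2p)^{2p-|\gamma|}(2/h)^{|\gamma|+2}a_{j-p}\le Ch^{-2}(4p/h)^pa_{j-p}.$$
Since $\binom jp\le(eN/p)^p$ and $N=r/h$, the $p$-th term is at most $Ch^{-2}(Crh^{-2})^pa_{j-p}$. With $b=C\sqrt r\,h^{-2}$ we obtain
$$a_{j+1}\le\sum_{p=0}^jb^{p+1}a_{j-p}.$$
By induction, $a_J\le(2b)^Ja_0$.

Define a right inverse $\mathcal T$ of $\Delta$ on polynomials by
$$\mathcal T(|x|^{2i}H)=\frac{|x|^{2i+2}H}{(2i+2)(2i+2k+n)}\qquad(H\in\mathcal H_k).$$
On homogeneous polynomials of any fixed degree, $\mathcal T^J$ has $L^2(S)$ norm at most $(J!)^{-2}$.

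Let $E=\mathcal T^J\Delta^Ju$, defined term by term, and let $P=u-E$. Using (2.3) and $(k+2J+1)^n\le CN^n(1+1/N)^k$, we get
$$\|E\|_r\le CN^n(J!)^{-2}r^{2J}a_J.$$
This proves the lemma. ∎

Since $\Delta^JP=0$, each homogeneous part of $P$ is a sum of terms $|x|^{2i}H$ with $H$ harmonic and $i<J$. Thus
$$P(z)=\sum_{k\ge0}p_k(z\cdot z;z),\qquad p_k(\sigma;\cdot)=\sum_{i<J}\sigma^iH_{k,i},\qquad H_{k,i}\in\mathcal H_k.\tag{3.3}$$
By (2.2) and (2.3), the series converges absolutely and uniformly for $|z|\le1/4$. The projection of $P(e^s\,\cdot)|_S$ onto $\mathcal H_k$ is
$$e^{ks}p_k(e^{2s};z)=D_k\int_SP(e^sy)Z_k(z,y)\,dy.\tag{3.4}$$

### 3.2. A nonnegative factor forces the frequency to drop

**Proposition 3.3.** There are positive constants $\varepsilon,A,N_0$, depending only on $n$ and $\Lambda$, with the following property. Let
$$N\ge N_0,\qquad \log N\le d\le N,\qquad T=A\log(eN/d),\qquad t_0\le-T^3.$$
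If $d\le Q'\le2d$ on $[t_0-2T,t_0+2T]$, then
$$\ell'(t_0+T)-\ell'(t_0-T)\ge\varepsilon dT.$$

*Proof.* We first fix a large number $L\ge1$, specified in Step 6, and put $\varepsilon=1/(16(L+3)^2)$. We then take $A$ large, and finally $N_0\ge A$ large. **In this proof the constants $C$ do not depend on $L$, $\varepsilon$ or $A$.** Since $d\ge\log N$, factors $N^C$ can be absorbed into $e^{Cd}$.

Suppose, for a contradiction, that $\ell'$ varies by less than $\varepsilon dT$ on $I=[t_0-T,t_0+T]$. Apply Lemma 3.2 with $J=\lfloor d/8\rfloor\ge d/16$. Because $t_0\le-T^3$, for large $A$ we get
$$\log\|E\|_{e^t}\le\ell(t)-dT^3/100\qquad(t\in I).\tag{3.5}$$
Recall that $ug=g^2q\ge0$ at real points. Define
$$F(t)=\log\int_S(ug)(e^ty)\,dy,\qquad G(t)=2\ell(t)-Q(t).$$

**Step 1: comparison of $F$ and $G$.** For $t\in I$, apply Lemma 2.1 with $K=\overline{\mathbb B}_{e^t}$, $\eta=d/N$ and $D=2d\log9$. Using (2.2) and (3.2), we find
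$$\log\max_{y\in S}|g(e^ty)|\le\ell(t)-Q(t)+CdT,\qquad\text{and hence}\qquad F(t)\le G(t)+CdT.\tag{3.6}$$

For a lower bound, put $m_0=\ell'(t_0)$ and
$$M=\max_{|t-t_0|\le2}e^{-m_0t}\|P(e^t\,\cdot)\|_{L^2(S)}.$$
Let the maximum be attained at $t_1$. By (3.4), $\|p_k(e^{2t};\cdot)\|_{L^2(S)}\le Me^{(m_0-k)t}$ for $|t-t_0|\le2$. Lemma 2.2 and Cauchy's inequality in $\sigma$ give
$$e^{(k+2i)t_0}\|H_{k,i}\|_{L^2(S)}\le MC^Je^{m_0t_0-|k-m_0|}.$$
Summing over $k$ and $i$, and using (2.3), we get $\|P\|_{e^{t_0}}\le Me^{m_0t_0+Cd}$. By (3.5), $\|P\|_{e^{t_0}}\ge\frac12e^{\ell(t_0)}$. Therefore
$$\log\|P(e^{t_1}\cdot)\|_{L^2(S)}\ge\ell(t_0)+m_0(t_1-t_0)-Cd\ge\ell(t_1)-CdT.$$
By (3.5), the last lower bound also holds with $u$ in place of $P$. Since $ug\ge e^{-Q(t_1)}u^2$ on the real sphere of radius $e^{t_1}$, we conclude that
$$F(t_1)\ge G(t_1)-CdT.\tag{3.7}$$

**Step 2: a scale at which $F$ is almost concave.** Put $\kappa=G'(t_1)$. Since $-Q$ is concave and $\ell'$ varies by less than $\varepsilon dT$,
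$$G(t)\le G(t_1)+\kappa(t-t_1)+2\varepsilon dT|t-t_1|\qquad(t\in I).$$
Let $t_*$ maximize
$$\Psi(t)=F(t)-\kappa(t-t_1)-16\varepsilon d(t-t_1)^2$$
on $I$. If $|t-t_1|\ge T/4$, then (3.6) and (3.7) give $\Psi(t)-\Psi(t_1)\le CdT-\varepsilon dT^2/2<0$ for large $A$. Hence $|t_*-t_1|\le T/4$, and so $|t_*-t_0|\le T/3$.

Define $m$ by $2m=\kappa+32\varepsilon d(t_*-t_1)$. Then $|2m-\kappa|\le dT\le AN$, so $|m|\le2AN$. For $|s|\le L+3$, maximality and the choice of $\varepsilon$ give
$$F(t_*+s)\le F(t_*)+2ms+d.$$
We also have $F(t_*)\ge F(t_1)+\kappa(t_*-t_1)$, and $|G'-\kappa|\le3dT$ on $I$. Together with (3.7), these give, for the same $s$,
$$G(t_*+s)\le F(t_*)+2ms+CdT^2.$$

Now dilate the variable by $e^{t_*}$, and multiply $u,P,E,g$ by one positive constant, so that $t_*=0$ and $F(0)=0$. We keep the same notation. Then $d\le Q'\le2d$ on $[-T,T]$, and
$$F(s)\le2ms+d,\qquad G(s)\le2ms+CdT^2\qquad(|s|\le L+3).\tag{3.8}$$
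By (3.5), (3.6) and (3.8),
$$\Big|\int_SEg\Big|\le\exp(CdT^2-dT^3/100)\le\frac12.$$
Since $\int_Sug=1$, it follows that
$$\Big|\int_SPg\Big|\ge\frac12.\tag{3.9}$$
We will contradict (3.9).

**Step 3: the size of $q$ near each plane.** Put
$$\bar m=\max(m,d),\qquad \rho=\tfrac18\sqrt{d/\bar m},\qquad \beta=\log(2/\rho)+L+10.$$
Since $\bar m\le2AN$, we have $\beta\le T/11$ for large $A$. For $\xi\in\mathcal N$, define
$$Q_\xi(s)=\log\sup_{e^sK_\xi}|q|.$$
This function is convex because $K_\xi$ is balanced.

By (2.4), $Q(s-\beta)\le Q_\xi(s)\le Q(s+1)$. Hence $|Q_\xi-Q|\le2d\beta$ on $[-10\beta,10\beta]$. Comparing $Q_\xi'$ with difference quotients of step $8\beta$, we obtain
$$d/2\le Q_\xi'\le3d\qquad\text{on }[-2\beta,2\beta],\ \text{ for every }\xi.\tag{3.10}$$

For $|s|\le L+3$ and $y\in S$, (2.4) and (3.10) give
$$q(e^sy)\le e^{Q_\xi(s)}(1+|y'|/\rho)^{3d}.\tag{3.11}$$
Since $\ell=(G+Q)/2$, (3.5) and (3.8) give, for the same $s$ and large $A$,
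$$\log\|E\|_{e^s}\le ms+\tfrac12Q_\xi(s).\tag{3.12}$$

**Step 4: passage to complex points.** At real points, $|P|\le\sqrt{ug}\,\sqrt q+|E|$. By the Cauchy–Schwarz inequality, (3.8), (3.11) and (3.12),
$$\int_S|P(e^sy)|\,(1+|y'|/\rho)^{-3d/2}\,dy\le\exp\big(ms+\tfrac12Q_\xi(s)+Cd\big).\tag{3.13}$$

Let $\theta=4\rho^2-|y'|^2/16$ and $X=|y'|/\rho$. We have $|\theta|\le1/16$, and $|k-\bar m|\le|k-m|+d$ for all $k\ge0$. Therefore
$$k\theta\le\bar m\theta+\frac{|k-\bar m|}{16}\le\frac d8-\frac{dX^2}{1024}+\frac{|k-m|}{16}.$$
Moreover $(1+X)^{3d/2}e^{-dX^2/1024}\le e^{Cd}$ for all $X\ge0$. Thus the decay of the kernel in Lemma 2.3 absorbs the weight in (3.13). From (3.4) we get, for $z\in\Omega_\xi$ and $|s|\le L+3$,
$$|p_k(e^{2s};z)|\le D_k|z_+|^k\exp\Big((m-k)s+\tfrac12Q_\xi(s)+\tfrac1{16}|k-m|+Cd\Big).$$

Apply Lemma 2.2 with $\mu=m-k$, and use (3.10). For $z\in\Omega_\xi$, $|s|\le L+1$ and $\sigma\in\mathbb C$, we obtain
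$$|p_k(\sigma;z)|\le D_k|z_+|^k\max(1,|\sigma|e^{-2s})^J\exp\Big((m-k)s+\tfrac12Q_\xi(s)-\tfrac12|k-m|+Cd\Big).\tag{3.14}$$
Since $|m|\le2AN\le2N^2$, we also have
$$\sum_{k\ge0}(k+1)^{2n}e^{-|k-m|/2}\le e^{Cd}.\tag{3.15}$$

**Step 5: division near each plane.** The point $z_\xi$ has coordinates $z_+=e^L$, $z_-=e^{-L}$, $z'=0$. Let $z\in z_\xi+\frac18e^LK_\xi$. Then
$$|z_+-e^L|\le e^L/8,\qquad z\in\Omega_\xi,\qquad |z\cdot z|\le|z_+|^2.$$
To estimate $P(z)$, use (3.14) with $s=\log|z_+|$ and $\sigma=z\cdot z$, and sum over $k$. To estimate $E(z)$, use Lemma 2.3, (3.12) and $4\rho^2m\le d$. With (3.10), this gives
$$|u(z)|\le|z_+|^m\exp\big(\tfrac12Q_\xi(L)+Cd\big).$$

Now apply Lemma 2.1 to the function $z_+^{-m}g$, using the principal branch of the power. Take $K=e^LK_\xi$, $\eta=1/8$ and $D=3d\log9$, which (3.10) permits. The result is
$$|g(z_\xi)|\le\exp\big(mL-\tfrac12Q_\xi(L)+Cd\big).\tag{3.16}$$

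**Step 6: orthogonality.** Apply (3.14) with $\bar\xi$ in place of $\xi$, and with $z=z_{\bar\xi}$, $s=-L$, $\sigma=1$. Since $Q_{\bar\xi}=Q_\xi$,
$$|p_k(1;z_{\bar\xi})|\le D_k\exp\Big(2kL-mL+2LJ+\tfrac12Q_\xi(-L)-\tfrac12|k-m|+Cd\Big).$$
Combining this with Lemma 2.4, (3.15) and (3.16), we get
$$\Big|\int_SPg\Big|=\Big|\sum_k\gamma_k^{-1}\int_{\mathcal N}p_k(1;z_{\bar\xi})\,g(z_\xi)\,d\xi\Big|\le\sup_\xi\exp\Big(2LJ-\frac{Q_\xi(L)-Q_\xi(-L)}2+Cd\Big).$$
By (3.10) and $J\le d/8$, the right side is at most $\exp(Cd-Ld/4)$. Since $C$ does not depend on $L$, the choice $L=4C+4$ contradicts (3.9). ∎

### 3.3. Proof of Theorem 3.1

Put $d_0=(N/\log N)^{1/3}$, so that
$$N/d_0=d_0^2\log N=\Theta.$$
Since $N$ is large, $d_0\ge2\log N$.

**Degrees above $d_0$.** For each $j\ge1$ with $d_j:=2^{-j}N>d_0/2$, consider the interval
$$I_j=\{t\le0:\ d_j<Q'(t)\le2d_j\}.$$
Let $\omega_j$ be the oscillation of $\ell'$ on $I_j$. The intervals are disjoint and $\ell'$ is monotone, so $\sum\omega_j\le N$ by (3.2).

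Put $T_j=A\log(e2^j)$. Discard the part of $I_j$ lying in $[-T_j^3,0]$, and divide the rest into intervals of length $4T_j$ and a remainder. Proposition 3.3 gives
$$|I_j|\le T_j^3+8T_j+\frac{4\omega_j}{\varepsilon d_j}.$$
Consequently
$$\sum_jd_j|I_j|\le CN\sum_j2^{-j}j^3+C\sum_j\omega_j\le CN.$$
The intervals $I_j$ cover $\{t\le0:Q'(t)>d_0\}$. Hence there is $t_2\in[-C\Theta,0]$ such that
$$Q(t_2)\ge-CN,\qquad Q'\le d_0\ \text{ on }(-\infty,t_2).\tag{3.17}$$

**Degrees below $d_0$.** Expand $q=\sum q_j$ into homogeneous polynomials, and put
$$\tilde Q(t)=\max_j\big(jt+\log\max_S|q_j|\big).$$
This function is convex and piecewise affine, with nonnegative integer slopes. By Cauchy's inequality and (2.2),
$$Q(t-2)-1\le\tilde Q(t)\le Q(t).$$
So its slopes on $(-\infty,t_2-1]$ are at most $4d_0$, and it has at most $4d_0$ corners there.

Let $Y=A'd_0\log N$, where $A'$ is a large constant. There is then a point
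$$t_3\in[t_2-Cd_0Y,\ t_2-Y]$$
such that $\tilde Q$ is affine on $[t_3-Y,t_3+Y]$. Call its slope there $j$. Dilate by $e^{t_3}$ and normalize so that $\max_S|q_j|=1$ and $\|u\|_1=1$, keeping $u=gq$. Then
$$\max_S|q_i|\le e^{-Y|i-j|}\qquad\text{for all }i.\tag{3.18}$$

We claim that $j=0$. Suppose that $j\ge1$, and consider
$$\mathcal I=\int_{|\zeta|=1}\int_S\zeta^{-j}\,u(\zeta y)\,\overline{g(\zeta y)},$$
taken with respect to probability measures. Lemma 2.1, with $K=\overline{\mathbb B}_1$ and $\eta=1/N$, gives $|g(\zeta y)|\le N^{Cd_0}$.

First we bound $\mathcal I$ from above. Write $u=P+E$ as in Lemma 3.2 with $J=1$. The harmonic function $P$ contributes $\sum_k\int_SP_k\,\overline{g_{k-j}}$. This is zero, because $P_k$ is orthogonal to polynomials of lower degree. Since $t_3\le-Y$, we have $\|E\|_1\le N^Ce^{-Y/2}$. Thus
$$|\mathcal I|\le e^{-Y/2}N^{Cd_0}.$$

Next we bound it from below. By (3.18), $|\zeta^{-j}q(\zeta y)-q(y)|\le8e^{-Y}$ and $|q(\zeta y)|\le2$. Since $q(y)\ge0$,
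$$\operatorname{Re}\big(\zeta^{-j}q(\zeta y)\big)\ge|q(\zeta y)|-16e^{-Y}.$$
As $u\bar g=q|g|^2$ and $|q||g|^2\ge|u|^2/2$, we obtain
$$\operatorname{Re}\mathcal I\ge\frac12\sum_k\|u_k\|_{L^2(S)}^2-e^{-Y}N^{Cd_0}.$$
We have $\sum_k\max_S|u_k|=1$, and $\sum_kk\max_S|u_k|\le N$ by (3.2). So some $k\le2N$ has $\max_S|u_k|\ge1/(4N+2)$. By (2.3), $\sum_k\|u_k\|^2_{L^2(S)}\ge N^{-C}$. The two bounds for $\mathcal I$ are incompatible when $A'$ is large, which proves the claim.

With $j=0$, (3.18) and (2.2) give $1/2\le|q|\le3/2$ in $\mathbb B_1$. In the original variables, this implies $|q|\ge\frac13e^{Q(t_3)}$ in $\mathbb B_{e^{t_3}}$. Finally $t_3\ge-C\Theta$, and (3.17) gives
$$Q(t_3)\ge-CN-Cd_0\Theta\ge-CN.\qquad∎$$

## 4. Proof of Theorem B and Corollary C

The proofs in this section work with any outer radius $R>1$ in place of $2$, with constants that also depend on $R$.

Write $f^*(z)=\overline{f(\bar z)}$. By treating $(f+f^*)/2$ and $(f-f^*)/2i$ separately, we may assume that $f$ is real and $f\not\equiv0$.

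Fix $x_0\in B_1$. Make the substitution $z\mapsto x_0+c\,(a_{ij}(x_0))^{1/2}z$, with $c$ small. Divide $f$ by its supremum, and divide $u$ by $C\sup_{B_2}|u|$. By (F1) and (F3), we then have
$$|u|,|f|\le1\ \text{ in }\mathbb B_{1000},\qquad\sup_{\mathbb B_1}|u|\ge e^{-CN},$$
and $u$ satisfies an equation of the form (3.1). The sub-mean value inequality gives
$$\big\|\log|u|\big\|_{L^1(\mathbb B_{900})}\le CN.\tag{4.1}$$

**Choice of a denominator.** The second Cousin problem is solvable in a ball. So there is a holomorphic function $q_0$ in $\mathbb B_{1000}$ whose zero divisor is the polar divisor of $f/u$. It divides $u$. By (4.1), the plurisubharmonic function $\varphi=\log|q_0|$ therefore has Riesz mass at most $CN$ in $\mathbb B_{500}$.

We normalize $q_0$ in the standard way. Let $\varphi_1$ be the convolution of $\varphi$ with a fixed radial mollifier supported in $\mathbb B_1$. Then $\varphi_1-\varphi$ is the convolution of the Riesz measure with an integrable kernel supported in $\mathbb B_1$. Hence $\|\varphi_1-\varphi\|_{L^1(\mathbb B_{400})}\le CN$.

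The coefficients of the positive current $i\partial\bar\partial\varphi$ are dominated by the Riesz measure. So the derivatives of $i\partial\bar\partial\varphi_1$ of any fixed order are $O(N)$ in $\mathbb B_{400}$. The $\partial\bar\partial$-lemma with interior estimates gives a real-valued $\psi$ in $\mathbb B_{300}$ with $|\psi|\le CN$ and $\partial\bar\partial\psi=\partial\bar\partial\varphi_1$. Write $\varphi_1-\psi=\operatorname{Re}h_1$ with $h_1$ holomorphic. Then $q_1=q_0e^{-h_1}$ satisfies $\|\log|q_1|\|_{L^1(\mathbb B_{300})}\le CN$.

The polar divisor is invariant under conjugation, so $q_1^*=e^hq_1$ for some holomorphic $h$. The function $h+h^*$ takes values in $2\pi i\mathbb Z$ and is real at real points, so it vanishes. Hence $q=e^{h/2}q_1$ is real. Since $|q|^2=|q_1q_1^*|$,
$$\big\|\log|q|\big\|_{L^1(\mathbb B_{300})}\le CN.\tag{4.2}$$

The functions $g=u/q$ and $p=qf/u$ are holomorphic, and $\log|p|\le\log|q|-\log|u|$. From (4.1), (4.2) and the sub-mean value inequality,
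$$|p|,|q|\le e^{CN}\ \text{ in }\mathbb B_{100},\qquad\sup_{\mathbb B_1}|q|\ge e^{-CN}.$$

**The denominator has one sign.** Let $x$ be a real point with $u(x)=0$ and $\nabla u(x)\ne0$. Using $u$ as a local analytic coordinate, we see that $f/u$ is holomorphic near $x$. Thus $q(x)\neq0$.

The real zeros of $q$ therefore lie in $\{u=|\nabla u|=0\}$. This closed set has Hausdorff dimension at most $n-2$ [HS], so its complement in a real ball is connected. After a change of sign, $q\ge0$ at real points.

**Conclusion.** Apply Theorem 3.1 to a constant multiple of $q$, with $CN$ in place of $N$. It gives $|q|\ge e^{-CN}$ in a complex ball of radius $e^{-C\Theta}$. In that ball $f/u=p/q$ is holomorphic and bounded by $e^{CN}$. The extensions obtained for different $x_0$ agree on overlaps. This proves Theorem B.

For Corollary C, (F1) shows that $v$ is holomorphic in $B_{3/2}^c$ and bounded there by $C\sup_{B_2}|v|$. Apply Theorem B with outer radius $3/2$, and then Cauchy's inequalities. ∎

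## 5. Proof of Theorem A and Corollary D

We need to know that the zero set controls the growth linearly. A qualitative statement of this kind is in [LL].

**Proposition 5.1.** If $Z(u)=Z(v)$, then $\sup_{B_{3/2}}|v|\le e^{CN}\sup_{B_1}|v|$.

*Proof.* Apply Corollary C in small balls, to both $(u,v)$ and $(v,u)$. It shows that $v/u$ is analytic and has no zeros in $B_2$. We may therefore assume that $uv\ge0$. Normalize $\sup_{B_2}|u|=1$, and put $M(r)=\sup_{B_r}|v|$.

Fix $r\in[1,7/4]$, and let $\mathcal L^\dagger$ be the formal adjoint of $\mathcal L'$. By (F1) and the linear Cauchy–Kovalevskaya theorem [H, §9.4], there is a function $\Phi$ with
$$\mathcal L^\dagger\Phi=u\ \text{ in }\{r-2\sigma\le|x|\le r\},\qquad \Phi=|\nabla\Phi|=0\ \text{ on }\partial B_r,\qquad\|\Phi\|_{C^2}\le C.$$
Here $\sigma\in(0,1/8)$ and $C$ depend only on $n$ and $\lambda$.

Let $\chi$ be a cutoff equal to $1$ for $|x|\ge r-\sigma$ and to $0$ for $|x|\le r-3\sigma/2$. Green's formula gives $\int_{B_r}v\,\mathcal L^\dagger(\chi\Phi)=0$. Therefore
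$$\int_{B_r}|uv|=\int_{B_{r-\sigma}}v\,\big(u-\mathcal L^\dagger(\chi\Phi)\big)\le CM(r-\sigma).\tag{5.1}$$

Normalize $M(r-\sigma)=1$. Let $0<h\le1/2$ and $|x|+h\le r'\le r$. By (F1), (F2) and (5.1),
$$\sup_{\mathbb B_{ch}(x)}|uv|\le Ch^{-n}M(r')^{1-\vartheta}.$$
Now divide by $u$, using Lemma 2.1 in a complex ball of fixed small radius centred at $x$, with $\eta$ comparable to $h$. By (F3), the supremum of $|u|$ on that ball is at least $e^{-CN}$, and we may take $D=CN$. We obtain
$$|v(x)|\le h^{-CN}M(r')^{1-\vartheta}.$$

With $r_j=r-2^{-j}\sigma$, this gives
$$\log M(r_j)\le CNj+(1-\vartheta)\log M(r_{j+1})\qquad(j\ge1).$$
Since $M(r)<\infty$, iteration yields $\log M(r_1)\le CN\sum_jj(1-\vartheta)^{j-1}\le CN$.

Thus $M(r-\sigma/2)\le e^{CN}M(r-\sigma)$ for every $r\in[1,7/4]$. A bounded number of these steps leads from radius $1$ to radius $3/2$. ∎

**Proof of Theorem A.** Normalize $\sup_{B_{3/2}}|u|=\sup_{B_{3/2}}|v|=1$. By Proposition 5.1, both functions have supremum at least $e^{-CN}$ on $B_1$.

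Apply (F1) and Theorem B, with outer radius $5/4$, to $v/u$ and to $u/v$. Both ratios are holomorphic and bounded by $e^{CN}$ in $B_1^\delta$, where $\delta=e^{-C\Theta}$. This gives the Harnack inequality.

It also shows that $\log|v/u|$ is pluriharmonic in $B_1^\delta$, with absolute value at most $CN$. Its gradient on $B_1$ is therefore at most $CN/\delta\le e^{C\Theta}$. ∎

**Proof of Corollary D.** Wang [W] proved that every nonzero harmonic function in $B_8\subset\mathbb R^n$, $n\ge3$, satisfies
$$\log\frac{\sup_{B_2}|u|}{\sup_{B_1}|u|}\le C_n\big(1+\mathcal H^{n-1}(Z(u)\cap B_4)\big).$$
The case $n=2$ follows by adding a variable. Together with Theorem A, this proves part 1.

For part 2 we may assume that $\gamma>1$. By the pigeonhole principle, there are dyadic radii $R\to\infty$ with $N(u(R\,\cdot))\le C(\log R)^{\gamma-1}$. Along these radii $\Theta=o(\log R)$. Theorem A then gives
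$$\sup_{B_R}\big|\nabla\log|v/u|\big|\le R^{-1}e^{C\Theta}\to0.\qquad∎$$

## 6. Proof of Theorem E

The upper bound combines a Remez inequality with a growth lemma, as in [CLMM]. The iteration is related to the one in [DS2].

Normalize $\sup_{B_2}|u|=\sup_{B_2}|v|=1$. The Remez inequality of Logunov and Malinnikova [LM3], together with the usual doubling estimates and a covering, gives
$$|\{x\in B_{3/2}:|u(x)|<\eta\}|\le C\eta^{c/N}\qquad(0<\eta<1).\tag{6.1}$$

For $t\ge0$, put $f_t=(|v|-t|u|)_+$. This function is continuous, vanishes outside $D$, and is a subsolution in $D$. Hence it is a subsolution in $B_2$.

Suppose that $\{f_t>0\}\cap B_r$ has measure at most $\mu$. The local $L^2$–$L^\infty$ estimate for subsolutions, applied in balls of radius $C\mu^{1/n}$, gives
$$\sup_{B_{r-C\mu^{1/n}}}f_t\le\frac14\sup_{B_r}f_t.\tag{6.2}$$

For large $K$, set
$$t_j=K(1-2^{-j}),\qquad r_0=\tfrac32,\qquad r_{j+1}=r_j-C(2^{-j}/K)^{c/(nN)}.$$
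The total decrease of the radii is at most $CNK^{-c/(nN)}$. This is at most $1/2$ if $K=N^{C'N}$ with $C'$ large.

We claim that $f_{t_j}\le4^{-j}$ in $B_{r_j}$. This is clear for $j=0$. If it holds for $j$, then $|u|<2^{1-j}/K$ on $\{f_{t_{j+1}}>0\}\cap B_{r_j}$. Then (6.1) and (6.2) prove it for $j+1$. Letting $j\to\infty$ gives $|v|\le K|u|$ in $B_1$.

To prove optimality, let $(\varrho,\phi)$ be polar coordinates in the $(x_1,x_2)$-plane, and let $J_k$ denote the Bessel functions. For a large integer $M$, consider the harmonic function
$$u=e^{Mx_3}\big(J_M(M\varrho)\cos M\phi+\eta J_0(M\varrho)\big),\qquad\eta=\frac{5\,(3/2)^M}{M!}.$$
Since $|J_k|\le1$ and $J_M(M)\ge cM^{-1/3}$, we have $\sup_{B_1}|u|\ge cM^{-1/3}$ and $N(u)\le CM$.

We also have $|J_M(s)|\le(s/2)^M/M!$ for $s\ge0$, and $J_0(3)<-1/4$. So $u>0$ on $\{\varrho=0\}$ and $u<0$ on $\{\varrho=3/M\}$. The nodal domain $D$ containing the origin therefore lies in $\{\varrho<3/M\}$, and $\sup_D|u|\le2\eta e^{2M}$.

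For $v=u\mathbf 1_D$, the constant in Theorem E must be at least
$$\frac{\sup_{B_2}|u|}{\sup_D|u|}\ge C^{-M}M!\ge N^{cN}.\qquad∎$$
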